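\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\usepackage[inner=3cm,outer=3cm,bottom=4cm,top=4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FL}{(-\Delta)^{s}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent\textbf{#1)} \emph{#2}}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp regularity in the fractional Stefan problem]{Sharp regularity of the free boundary in the one-phase fractional Stefan problem}
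\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stefan problem, fractional diffusion, free boundaries, singular points, extinction rates, obstacle problem.}
\subjclass[2020]{35R35, 35R11, 80A22, 35B65}

\begin{abstract}
We consider general bounded solutions of the one-phase fractional Stefan problem $\partial_th+\FL(h-L)_+=0$ in $\R^N$, for $1/2<s<1$. Wherever the initial enthalpy is $C^2$, we prove that the whole free boundary, singular points included, is the graph of a melting time of class $C^{1,\alpha}$ with
\[
\alpha=\min\{2s-1,\,2-2s\}.
\]
At $s=3/4$ we obtain every $\alpha<1/2$. For $s>3/4$ the exponent is optimal in all dimensions, as shown by the melting of a slab.

The value $s=3/4$ separates two kinds of extinction. Below it, the ice that remains a time $\tau$ before a singularity is always at least as thick as the diffusion length $\tau^{1/(2s)}$. Above it, the ice can be much thinner, and the sharp lower bound is $\tau^{1/(3-2s)}$. The regularity result also holds for the parabolic obstacle problem for the fractional Laplacian.
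\end{abstract}

\maketitle

\small
\setcounter{tocdepth}{1}
\tableofcontents
\normalsize

\section{Introduction}

This paper deals with the melting front of the one-phase Stefan problem with fractional diffusion in $\R^N$, $N\ge1$. The unknown is a bounded enthalpy $h=h(x,t)$ satisfying
\begin{align}
\partial_th+\FL u=0,\quad u=(h-L)_+\qquad&\text{in}\quad\R^N\times(0,\infty),\label{P}\tag{P}\\
h(\cdot,0)=h_0\qquad&\text{on}\quad\R^N.\label{IC}\tag{IC}
\end{align}
Here $u$ is the temperature, $L$ is the latent heat, and
\[
\FL f(x)=\textup{P.V.}\int\big(f(x)-f(y)\big)K(x-y)\dd y,\qquad K(y)=c_{N,s}|y|^{-N-2s}.
\]
Del Teso, Endal and V\'azquez \cite{DEV} showed that this problem has free boundaries in spite of the long-range diffusion, and they described them for a family of selfsimilar solutions. They left open the behaviour of the free boundary of a general solution as a surface in space-time.

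They also proved that water never refreezes. The water region is therefore
\[
\Omega:=\{u>0\}=\{t>\Gamma(x)\},\qquad \Gamma(x):=\inf\{t>0:u(x,t)>0\},
\]
and $\Gamma$ is called the \emph{melting time}. The complement of $\Omega$ is the ice. Where $\nabla\Gamma\ne0$, the front advances with normal speed $1/|\nabla\Gamma|$. Fronts collide, holes open and grains vanish at the remaining points, which we call \emph{singular}. In the classical problem $s=1$, a collision of two fronts produces a corner of $\Gamma$. We study what happens for $1/2<s<1$, the range in which the diffusion is the leading term of the equation.

\subsection*{Outline of results}
The main results are stated in Section \ref{sec.def}. Away from $s=3/4$, the melting time is of class $C^{1,\alpha}$ with $\alpha=\min\{2s-1,2-2s\}$. For $s>3/4$ this is best possible. We do not prove optimality for $s\le3/4$.

A formal computation explains the two exponents. Let $w=\int_0^tu\dd t'$, and consider a thin layer of ice of half-width $\rho$ that melts slowly. Near the layer $u$ is almost $s$-harmonic and vanishes on a hyperplane, so $u\approx|x_1|^{2s-1}$. On the other hand $w\approx x_1^2$. The layer should then last for a time $w/u\approx\rho^{3-2s}$. This picture is consistent only if that time exceeds the diffusion time $\rho^{2s}$, that is, only if $s>3/4$.

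The proof does not classify the singularities. In Section \ref{sec.prel} we show that $\Gamma$ is semiconcave. Then we zoom in on a free boundary point with slope $p=\nabla\Gamma\neq0$. Section \ref{sec.thin} follows the ratio between $w$ and $u$ through the scales at which the ice is thin. It produces a radius $r_*\gtrsim|p|^{1/\alpha}$ at which the ice is thick and the front is slow. In Section \ref{sec.thick} we compare the solution with its dilations, and find that thick ice lasts long and its front cannot accelerate abruptly. Sections \ref{sec.osc} and \ref{sec.reg} turn this into a $C^{1,1/2}$ estimate below the scale $r_*$. The estimate has to be uniform in the speed of the front, so the known results at regular points cannot be used. The endpoint $\alpha=2-2s$ is reached in Section \ref{sec.end}, and its optimality is proved in Section \ref{sec.slab}. Section \ref{sec.com} lists open problems, and two appendices collect auxiliary results.

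\medskip
\noindent\textbf{Some related works.}
The temperature is continuous by \cite{AC}. Chu, Kim, Kim and Nam \cite{CKKN} showed that $w$ solves a parabolic fractional obstacle problem, as in Duvaut's classical transformation. The solutions of that problem were studied by Caffarelli and Figalli \cite{CF}. For $s<1/2$, Ros-Oton and Torres-Latorre \cite{RT} proved that its whole free boundary is a $C^{1,\alpha}$ graph for some $\alpha>0$.

For $s>1/2$, the free boundary is $C^{1,\alpha}$ near regular points \cite{BFR,FRS}. This was improved by Kukuljan \cite{Kuk}, and Svinger and Weidner \cite{SW} recently found the optimal regularity near such points. At the other points, Figalli, Ros-Oton and Serra \cite{FRS} prove $w=O(r^{2-\veps})$, but these works give no regularity of the free boundary there. For extinction rates in the classical problem see \cite{FRT,KW}. A $C^1$ melting time is obtained for the thin Stefan problem in \cite{CCT}.

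Several of our tools adapt known ideas. The comparison of $\nabla w$ with $\partial_tw$ and the alternative between thin and thick ice go back to Caffarelli \cite{Caf77,Caf78}. Semiconvexity is central in \cite{CF,BFR,FRS,RTW}. Lemma \ref{lem.comp} is a parabolic form of an argument of Ros-Oton and Serra \cite{RS}; see also \cite{BKK,FRS}. The factorization $-\Delta=(-\Delta)^{1-s}\FL$ of Section \ref{sec.slab} was used by Silvestre \cite{Sil}.

\begin{remark}\rm
Replacing $h$ by $h-L$, we take $L=0$ from now on. Thus $u=h_+$, and $h_-=\max\{-h,0\}$ is the heat that the ice still needs in order to melt.
\end{remark}

\noindent\textbf{Notation and conventions.}
Throughout, $1/2<s<1$ and $\Lop:=\partial_t+\FL$. Equations are understood in distributions. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. We set $I_r=(-r^{2s},r^{2s})$ and $Q_r=B_r\times I_r$. The cut-off $\chi_r=\chi(\cdot/r)$ is smooth and radially nonincreasing, equals $1$ in $B_{2r}$, and is supported in $B_{3r}$. We use the averages and tails
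\[
\av{f}_r:=r^{2s}\int\frac{f(y)\dd y}{(r+|y|)^{N+2s}},\qquad \T_rf(x):=\int\big(1-\chi_r(y)\big)f(y)K(x-y)\dd y .
\]
Note that $\Lop(\chi_rf)=\Lop f+\T_rf$ in $B_{2r}$. Spatial integrals of derivatives that are only measures are understood after mollification, with uniform bounds.

\section{Definitions and main results}\label{sec.def}

Solutions are the bounded very weak solutions of \cite[Definition 2.1]{DEV}. We use the following facts from \cite[Theorems 2.3, 2.4 and 5.1]{DEV}. Each $h_0\in L^\infty(\R^N)$ gives a unique solution, and the comparison principle holds. The temperature is continuous for $t>0$, and up to $t=0$ on open sets where it is initially continuous. Once positive at a point, it stays positive there. Moreover $h_-$ is nonincreasing in time, by comparison with the stationary solutions $\min\{h(\cdot,t^*),0\}$.

We take $h$ weakly continuous in time and put $w(x,t)=\int_0^tu(x,t')\dd t'$. Then $\Omega=\{w>0\}$ and
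\begin{equation}\label{eq.w}
h=h_0-\FL w,\qquad \Lop w=h_0+h_-,\qquad \Lop u=\partial_th_-\le0 .
\end{equation}
In $\Omega$ we have $\Lop w=h_0$ and $\Lop u=0$.

\begin{theorem}[Regularity of the free boundary]\label{thm.main}
Let $h_0\in L^\infty(\R^N)$ be of class $C^2$ in an open set $U$, and let $O=\{x\in U:0<\Gamma(x)<\infty\}$. Then:
\begin{enumerate}[\rm(a)]
\item \textup{(Graph)} $O$ is open, $\partial\Omega\cap(U\times(0,\infty))$ is the graph of $\Gamma$ over $O$, and $\Gamma$ is locally semiconcave in $O$.
\item \textup{(Below the threshold)} If $1/2<s<3/4$, then $\Gamma\in C^{1,2s-1}_{\rm loc}(O)$.
\item \textup{(At the threshold)} If $s=3/4$, then $\Gamma\in C^{1,\alpha}_{\rm loc}(O)$ for all $\alpha<1/2$.
\item \textup{(Above the threshold)} If $3/4<s<1$, then $\Gamma\in C^{1,2-2s}_{\rm loc}(O)$.
\end{enumerate}
\end{theorem}

Outside $U$ the data are merely bounded, and nothing is assumed on the geometry of the ice.

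\begin{theorem}[Optimality]\label{thm.slab}
Let $3/4<s<1$ and $N\ge1$. Let $h_0=-1$ in the slab $\{|x_1|<1\}$ and $h_0=\veps$ elsewhere, with $\veps>0$ small. Then $\Gamma$ attains a finite maximum $t_0>0$ at a point $x_0$ of the slab, and
\[
t_0-\inf_{B_r(x_0)}\Gamma\asymp r^{3-2s}\qquad\text{for all small } r>0 .
\]
In particular, $\Gamma$ is not $C^{1,\alpha}$ for any $\alpha>2-2s$.
\end{theorem}

The two theorems have the following immediate consequence.

\begin{corollary}[Extinction rates]
In Theorem \ref{thm.main}, let $x_0\in O$ with $\nabla\Gamma(x_0)=0$. For small $\tau>0$, the ice at time $\Gamma(x_0)-\tau$ contains the ball centred at $x_0$ of radius
\[
c\,\tau^{\frac1{2s}}\quad\text{if }s<\tfrac34,\qquad\qquad c\,\tau^{\frac1{3-2s}}\quad\text{if }s>\tfrac34 .
\]
The second rate is attained by some solutions. Hence singularities that are thinner than the diffusion length occur for every $s>3/4$ and for no $s\in(1/2,3/4)$.
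\end{corollary}

Finally, take $h_0=-\FL\varphi$. By \eqref{eq.w}, the function $w+\varphi$ is the solution of the obstacle problem of \cite{CF,BFR,FRS}. This gives our last statement.

\begin{corollary}[Obstacle problem]
Let $\varphi\in C^4_{\rm b}(\R^N)$, and let $v$ solve $\min\{\Lop v,v-\varphi\}=0$ with $v(\cdot,0)=\varphi$. For $t>0$, the whole free boundary $\partial\{v>\varphi\}$ is a graph $t=\Gamma(x)$ with the regularity given in Theorem \ref{thm.main}.
\end{corollary}

\section{Preliminary facts on general solutions}\label{sec.prel}

The linear facts (A1)--(A4) used below are stated in Appendix \ref{app.lin}.

\subsection{A comparison lemma}
The next lemma needs no information on the set where the equations hold.

\begin{lemma}\label{lem.comp}
Let $\xi$ and $v\ge0$ be defined in $\R^N\times I_r$ and continuous in $Q_r$, with $\av{|\xi|}_r$ and $\av{v}_r$ bounded. Assume that, for some $a,b>0$,
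\[
\av{\xi_+}_r\le a\ \text{ in }I_r,\qquad r^{2s}\Lop\xi\le a\ \text{ and }\ r^{2s}\Lop v\ge b\ \text{ in }Q_r\cap\{\xi>0\}.
\]
Then $\xi\le C(N,s)\,(a/b)\,v$ in $Q_{r/2}$.
\end{lemma}

\begin{proof}
Let $r=1$. By (A1) and (A2), $\xi\lesssim a$ in $Q_{7/8}$. The function $\tilde\xi=\xi_+\mathbf 1_{B_{7/8}}$ satisfies $\Lop\tilde\xi\lesssim a$ in $W=Q_{3/4}\cap\{\xi>0\}$. Take a smooth $\psi\ge0$ with $\psi=0$ in $Q_{1/2}$ and $\psi=1$ outside $Q_{3/4}$. For $C_1$ large and then $C_2$ large, $\tilde\xi-C_1a\psi-C_2(a/b)v$ is nonpositive outside $W$ for $t\in I_{7/8}$, and is a subsolution in $W$. The maximum principle concludes the proof.
\end{proof}

\subsection{Averages of the temperature}
Fix $(\bar x,\bar t)\in\partial\Omega$ with $\bar x\in U$ and $\bar t>0$. Until the end of Section \ref{sec.end}, the origin of space-time is placed at an arbitrary point of $\partial\Omega$ close to $(\bar x,\bar t)$. All radii are small, so that in particular $r^2\ll r^{2s}$. Constants may depend on the solution and on $(\bar x,\bar t)$, but not on the origin or the radii. The size of the temperature at scale $r$ is measured by
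\[
\uu_r:=r^{2s}\,\T_ru(0,0).
\]

\begin{lemma}\label{lem.av}
For $|t|\le(8r)^{2s}$ the following hold:
\begin{enumerate}[\rm(a)]
\item $u\lesssim\uu_r$ in $B_{8r}$, $\av{u}_r\asymp\uu_r$, and $r^{2s}\T_ru\asymp\uu_r$ in $B_{3r/2}$.
\item $\int_{B_{4r}}(r|\nabla u|+r^{2s}|u_t|)\lesssim r^N\uu_r$, and $r|\nabla\T_ru|+r^{2s}|\partial_t\T_ru|\lesssim r^{-2s}\uu_r$ in $B_{3r/2}$.
\item $r^{2s}\lesssim\uu_r$, and $(\rho/r)^{2s}\uu_r\le\uu_\rho\lesssim\uu_r$ for $\rho\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
At time $\bar t/2$ there is water, since otherwise the solution would be stationary from then on. So $u\ge c$ near time $\bar t$ on a fixed ball away from $\bar x$, and $\T_ru\gtrsim1$.

By Lemma \ref{lem.ut} we have $u_t\ge-C$, and hence $\FL u\le C$. For $x\in B_{8r}$, compare $u$ with its $s$-harmonic replacement in $B_\rho(x)$ and average over $12r<\rho<13r$. This gives
\[
u(x,t)\lesssim r^{2s}\T_ru(0,t)+r^{2s}\lesssim r^{2s}\T_ru(0,t).
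\]
Thus $\av u_r\asymp r^{2s}\T_ru$ at each time. Next test $\Lop u\le0$ with $(1-\chi_r)K(x-\cdot)$, whose fractional Laplacian is $O(r^{-2s}(r+|y|)^{-N-2s})$. Together with $u_t\ge-C$, this yields $|\partial_t\T_ru|\lesssim r^{-2s}\T_ru$. Parts (a) and (c) and the bounds on $\T_ru$ follow. For the integral of $|u_t|\le u_t+2C$, test $\Lop u\le0$ with $\chi_{2r}$. The bound on $\nabla u$ is (A3).
\end{proof}

Taking $v=\chi_ru$ in Lemma \ref{lem.comp}, we obtain the form of the comparison that is used most often.

\begin{corollary}\label{cor.comp}
Let $\xi$ be as in Lemma \ref{lem.comp}, with $Q_r\cap\{\xi>0\}\subset\Omega$. Then $\xi\lesssim(a/\uu_r)\,u$ in $Q_{r/2}$.
\end{corollary}

We will apply it in particular to the barriers
\begin{equation}\label{eq.barriers}
(e\cdot y-\ell)_+^s\qquad\text{and}\qquad\big(|e\cdot y|^{2s-1}-\ell^{2s-1}\big)_+,\qquad |e|=1,\ \ell>0,
\end{equation}
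which satisfy $\Lop\xi\le0$ where they are positive. We also use the function
\[
F_r:=h_0+\T_rw,\qquad\text{for which}\quad h=F_r-\FL(\chi_rw),\quad\Lop(\chi_rw)=F_r+h_-\quad\text{in }B_{2r}.
\]

\subsection{Semiconcavity of the melting time}
We now prove Theorem \ref{thm.main}(a). Write $\delta^2_Zf(Y)=f(Y+Z)+f(Y-Z)-2f(Y)$ for $Y,Z\in\R^{N+1}$.

\begin{proposition}\label{prop.semi}
In a neighbourhood of $(\bar x,\bar t)$ we have $|\nabla w|\le Cu$ and $D^2_{x,t}w\ge-Cu\,\mathrm{Id}$. There, $\partial\Omega$ is the graph of $\Gamma$, which is Lipschitz, and $\Gamma-C|x|^2$ is concave.
\end{proposition}

\begin{proof}
We work in a fixed cylinder centred at $(\bar x,\bar t)$, and shrink it at each step.

\step1{First derivatives.} Since $w$ and $\FL w$ are bounded and $2s>1$, $w$ is Lipschitz in $x$. The function $\xi=w(x,t)-w(x+z,t)$ can be positive only in $\Omega$, and $\Lop\xi\lesssim|z|$ there by \eqref{eq.w}. Corollary \ref{cor.comp} gives $|\nabla w|\le Cu$. So $w$ is nondecreasing in a cone of directions around the time axis, and $\partial\Omega$ is a Lipschitz graph. Moreover $\nabla w$ is continuous and vanishes outside $\Omega$.

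\step2{Second derivatives in $L^1$.} The function $g=Cu-\partial_jw$ is nonnegative in the cylinder, vanishes there outside $\Omega$, and solves $\Lop g=-\partial_jh_0$ in $\Omega$. By (A1), $\Lop g_+\le C$. Hence $\FL g_+\le C-\partial_tg\le C+|\nabla u|$. By (A3) and Lemma \ref{lem.av}(b), all second derivatives of $w$ in $(x,t)$ have locally bounded spatial integrals, uniformly in $t$.

\step3{Semiconvexity.} Let $\xi=-\delta^2_Z(\chi_rw)$, with $r$ fixed. By Step 2, $\av{|\xi|}_r\lesssim|Z|^2$. In the cylinder, $\xi$ can be positive only in $\Omega$. There $\Lop\xi\le-\delta_Z^2F_r\lesssim|Z|^2$, because $F_r$ is $C^{1,1}$ in $(x,t)$ by Lemma \ref{lem.av}(b). Corollary \ref{cor.comp} gives $D^2_{x,t}w\ge-Cu\,\mathrm{Id}$.

\step4{Level sets.} In $\Omega$, $w$ is $C^2$ and $w_t=u>0$. For small $\lambda>0$ the set $\{w=\lambda\}$ is a graph $t=\Gamma_\lambda(x)$ with $|\nabla\Gamma_\lambda|\le C$. With $Z=(e,\partial_e\Gamma_\lambda)$ and $|e|=1$, we have $\partial_e^2\Gamma_\lambda=-D^2w[Z,Z]/u\le C$. Finally $\Gamma_\lambda\to\Gamma$ as $\lambda\to0$.
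\end{proof}

From now on $p$ denotes any supergradient of $\Gamma$ at the origin, and $\nu=-p/|p|$ if $p\ne0$. Thus
\begin{align}
\Gamma(y)&\le p\cdot y+C|y|^2,\label{eq.tan}\\
\Gamma\big((1-\sigma)x+\sigma y\big)&\ge(1-\sigma)\Gamma(x)+\sigma\Gamma(y)-C\sigma(1-\sigma)|x-y|^2,\qquad0\le\sigma\le1.\label{eq.conc}
\end{align}

\section{Thin ice}\label{sec.thin}

\subsection{The slope at a given scale}
We define
\[
\ww_r:=r^{2+2s}\int\frac{w(y,0)\dd y}{(r+|y|)^{N+2+2s}},\qquad S_r:=\frac{\ww_r}{r\,\uu_r},\qquad m_r:=\ww_r+r^{2s}\uu_r .
\]
The number $S_r$ plays the role of the slope of $\Gamma$ at scale $r$. It should be compared with $r^{2s-1}$, the slope of the diagonal of $Q_r$. Each of $\uu_r$, $\ww_r$, $S_r$ changes by a bounded factor when $r$ does. Splitting the integral, we find for $\rho\le r$
\begin{equation}\label{eq.split}
\ww_\rho\lesssim\sum_{\rho'=2^j\rho\le r}\Big(\frac\rho{\rho'}\Big)^{2+2s}\sup_{B_{\rho'}}w(\cdot,0)+\Big(\frac\rho r\Big)^{2+2s}\ww_r .
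\end{equation}
If $w(\cdot,0)$ is replaced by $w(\cdot,t)$ with $|t|\le(8r)^{2s}$, then $\ww_r$ changes by $O(r^{2s}\uu_r)$. Semiconvexity then gives, for these times,
\begin{equation}\label{eq.wbounds}
\sup_{B_{4r}}\big(w+r|\nabla w|\big)+r^{2-N}\int_{B_{4r}}|D_x^2w|+r^{2+2s}\sup_{B_{3r/2}}|D^2_xF_r|\lesssim m_r .
\end{equation}

\begin{lemma}\label{lem.slope}
Assume that $B'\times I_r\subset\Omega$ for some ball $B'\subset B_r$ of radius $r/8$. Then
\[
|F_r|+r|\nabla F_r|+h_-\lesssim r^{-2s}m_r\ \text{ in }Q_r,\qquad|\nabla w|\lesssim(S_r+r^{2s-1})\,u\ \text{ in }Q_{r/2}.
\]
Even without that assumption, $|p|\lesssim S_r+r^{2s-1}$.
\end{lemma}

\begin{proof}
At each time, $F_r$ is affine in $B_r$ up to an error $O(r^{-2s}m_r)$, by \eqref{eq.wbounds}. In $B'$ we have $F_r=u+\FL(\chi_rw)$. Testing this with smooth functions supported in $B'$ bounds the affine part, and hence $F_r$ and $\nabla F_r$. In the interior of the ice $\FL(\chi_rw)\le0$, so $h\ge F_r$. As $h_-$ is monotone in time, its bound follows. For $\nabla w$, apply Corollary \ref{cor.comp} to $\xi=\pm\partial_j(\chi_rw)$ with $a\asymp m_r/r$.

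If $|p|\ge Cr^{2s-1}$ with $C$ large, then \eqref{eq.tan} provides the ball $B'$. The bound on $\nabla w$ gives $\Gamma(y)\gtrsim-(S_r+r^{2s-1})|y|$ near $0$, and we conclude by \eqref{eq.tan}.
\end{proof}

\subsection{Decay of the slope}

\begin{definition}\rm
The radius $r$ is \emph{$\delta$-thick} if $\{y\in B_r:\Gamma(y)\ge-2r^{2s}\}$ contains a ball of radius $\delta r$. Otherwise it is \emph{$\delta$-thin}.
\end{definition}

Let $G=c\,|y|^{2s-N}$ be the fundamental solution of $\FL$, and fix $q<\infty$ with $G\in L^{q'}_{\rm loc}$.

\begin{lemma}\label{lem.thin}
Let $r$ be $\delta$-thin with $\delta$ small, and assume $S_r\gtrsim r^{2s-1}$. Put $\veps=\delta^{1/q}+r^{2s-1}/S_r$. Then:
\begin{enumerate}[\rm(a)]
\item $\uu_\rho\gtrsim(\rho/r)^{2s-1}\uu_r$ for $C\delta r\le\rho\le r$.
\item At time $0$, $\big(\fint_{B_r}|h|^q\big)^{1/q}\lesssim\veps\,r^{-2s}\ww_r$.
\item At time $0$, $w=w_1-G*(h\mathbf 1_{B_r})$ in $B_r$, where $r^2|D^2w_1|+r^3|D^3w_1|\lesssim\ww_r$ in $B_{r/2}$.
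\item $\ww_\rho\lesssim\big((\rho/r)^2+\veps\big)\ww_r$ for $\rho\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By semiconcavity, $\Gamma\ge-2r^{2s}$ on the convex hull of $\{y\in B_r:\Gamma(y)\ge-r^{2s}\}$. This hull contains $0$ and contains no ball of radius $\delta r$. So the ice in $Q_r$ lies in a slab $\{|e\cdot y|\le C\delta r\}$. Corollary \ref{cor.comp} with the second barrier in \eqref{eq.barriers} gives (a).

Lemma \ref{lem.slope} applies, and $m_r\asymp\ww_r$. Part (b) follows because $h_-$ is supported in the slab and $u\lesssim\uu_r$. By H\"older's inequality,
\[
|G*(h\mathbf 1_{B_r})|\lesssim\veps\,\ww_r\,(1+|y|/r)^{2s-N}.
\]
The function $w_1=\chi_rw+G*(h\mathbf 1_{B_r})$ solves $\FL w_1=F_r$ in $B_r$. Since $F_r\in C^2$ and $2+2s>3$, interior estimates give (c).

Finally, $w\ge0$ and $w(0,0)=0$. So at time $0$ and for $|y|<r/2$,
\[
w(y)\le w(y)+w(-y)-2w(0)\lesssim\big(|y|^2/r^2+\veps\big)\ww_r .
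\]
Part (d) follows from \eqref{eq.split}.
\end{proof}

Fix an exponent $\alpha$ with
\begin{equation}\label{eq.alpha}
0<\alpha\le2s-1,\qquad\alpha<2-2s .
\end{equation}
Parts (a) and (d) give $S_{\theta r}\lesssim(\theta^{2-2s}+\veps\theta^{-2s})S_r$ for $\theta\ge C\delta$. We choose $\theta$ small, then $\delta$ small, and keep both fixed. For every sufficiently large $\Lambda$ we obtain
\begin{equation}\label{eq.decay}
r\text{ is $\delta$-thin and }S_r\ge\Lambda r^{2s-1}\quad\Longrightarrow\quad S_{\theta r}\le\theta^\alpha S_r .
\end{equation}
Let $r_k=\theta^kr_0$, where $r_0$ is small and fixed.

\begin{proposition}\label{prop.rstar}
If $p\ne0$, there is a first $k$ such that $r_*:=r_k$ is $\delta$-thick and $S_{r_*}\ge\Lambda r_*^{2s-1}$. Moreover, $|p|\lesssim S_{r_*}\le C(\Lambda,r_0)\,r_*^\alpha$.
\end{proposition}

\begin{proof}
Suppose that $r_k$ fails one of the two conditions. Either $S_{r_k}<\Lambda r_k^{2s-1}\le\Lambda r_k^\alpha$, and then $S_{r_{k+1}}\lesssim\Lambda r_{k+1}^\alpha$, or \eqref{eq.decay} applies. By induction, $S_{r_k}\le C(\Lambda,r_0)r_k^\alpha$ up to and including the first good index. If there were no such index, Lemma \ref{lem.slope} would give $p=0$. The same lemma bounds $|p|$ by $S_{r_*}$.
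\end{proof}

\section{Thick ice}\label{sec.thick}

\subsection{Lifetime of thick ice}
The danger is that a sudden change at a much larger scale raises the temperature and melts a thick piece of ice at once. We exclude this by comparing $u$ with its dilations.

\begin{lemma}\label{lem.life}
Let $r$ be $\delta'$-thick for some $\delta'\in(0,1)$, and let $T=\Gamma(x_*)$ be the maximum of $\Gamma$ in $\overline{B_r}$. Then, with constants independent of $\delta'$,
\[
(\delta')^{N+4}S_r\lesssim r^{2s-1}+T/r\lesssim r^{2s-1}+|p| .
\]
\end{lemma}

\begin{proof}
The second inequality is \eqref{eq.tan}. For the first we may assume $S_r\ge Cr^{2s-1}$ with $C$ large.

\step1{Heat balance.} At time $t_1=-2r^{2s}$, $w$ vanishes in a ball $B'\subset B_r$ of radius $\delta'r$. There $h=h_0+w*K\le0$. Since $\Delta K$ is a positive multiple of $|y|^{-N-2-2s}$,
\[
\Delta h\ge c\,r^{-2-2s}\ww_r-C\gtrsim r^{-2-2s}\ww_r\qquad\text{in }B'.
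\]
So $-h\gtrsim(\delta')^2r^{-2s}\ww_r$ in the concentric ball of half the radius. At time $T'=\max\{T,r^{2s}\}$ we have $h\ge0$ in $B_r$. Test \eqref{P} with a bump function supported in the half ball. We get
\begin{equation}\label{eq.balance}
(\delta')^{N+4}\ww_r\lesssim\int_{t_1}^{T'}\av u_r\dd t .
\end{equation}
If $T\le r^{2s}$, Lemma \ref{lem.av} finishes the proof. Assume then that $R:=T^{1/(2s)}>r$. This radius is small, because $T\lesssim r$. It suffices to prove
\begin{equation}\label{eq.lambda}
\av u_r(t)\lesssim\lambda^s\uu_r\qquad\text{for }0<t<T,\quad\lambda:=\frac{5T}{T-t},
\end{equation}
since the right-hand side of \eqref{eq.balance} is then $O(T\uu_r)$.

\step2{Growth between scales.} By \eqref{eq.tan}, $|p|r\ge T/2$. Hence $Q_\rho\cap\{\nu\cdot y>4r\}\subset\Omega$ for all $\rho\le R$. Corollary \ref{cor.comp} with the first barrier in \eqref{eq.barriers} gives
\begin{equation}\label{eq.grow}
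\uu_\rho\lesssim(\rho/r)^s\uu_r\qquad\text{for }r\le\rho\le R .
\end{equation}

\step3{Dilation.} Let $\rho=R/\lambda$. If $\rho\le r$, then $\av u_r(t)\lesssim\uu_R$, and \eqref{eq.grow} gives \eqref{eq.lambda}. Otherwise put
\[
\tilde u(y,t')=u\big(y_\lambda,\lambda^{2s}(t'-t)\big),\qquad y_\lambda=x_*+\lambda(y-x_*),
\]
and consider the cylinder $(x_*,t)+Q_\rho$. If $\tilde u(y,t')=0$ at one of its points, then $\Gamma(y_\lambda)\ge-T$. By \eqref{eq.conc},
\[
\Gamma(y)\ge\Big(1-\frac1\lambda\Big)T-\frac T\lambda-\frac{CR^2}\lambda\ge T-\frac{3T}\lambda=t+\frac{2T}\lambda\ge t+\rho^{2s}.
\]
So $\{u>0\}\subset\{\tilde u>0\}$ in the cylinder. Apply Lemma \ref{lem.comp} there, with $\xi=u$ and $v=\chi_\rho(\cdot-x_*)\tilde u$. By Lemma \ref{lem.av} we can take $a\asymp b\asymp\uu_R$. Thus $u(y,t)\lesssim u(y_\lambda,0)$ for $|y-x_*|<\rho/2$. Changing variables in this ball, and using $\av u_\rho(t)\lesssim\uu_R$ outside it,
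\[
\av u_r(t)\lesssim\av u_{\lambda r}(0)+(r/\rho)^{2s}\uu_R\lesssim\uu_{\lambda r}.
\]
Since $\lambda r\le R$, \eqref{eq.grow} gives \eqref{eq.lambda}.
\end{proof}

Until the end of Section \ref{sec.reg} we assume $p\neq0$, and $T$ and $x_*$ correspond to $r=r_*$. If $\Lambda$ is large, Lemmas \ref{lem.slope} and \ref{lem.life} give
\begin{equation}\label{eq.regular}
|p|\asymp S_{r_*}\asymp T/r_*,\qquad\Lambda\,r_*^{2s-1}\lesssim|p|,
\end{equation}
with constants independent of $\Lambda$ and $r_0$.

\subsection{A bound for the time derivative}
At scale $\rho$, the temperature varies on the time scale $|p|\rho$ of the front. This is much longer than the time scale $\rho^{2s}$ given by Lemma \ref{lem.av}.

\begin{lemma}\label{lem.acc}
If $\Lambda$ is large, then for $\rho\le r_*$ and $|t|\le2\rho^{2s}$,
\[
\rho^{-N}\int_{B_{4\rho}}|u_t|+\rho^{2s}\sup_{B_{3\rho/2}}|\partial_t\T_\rho u|\lesssim\frac{\uu_\rho}{|p|\rho}.
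\]
\end{lemma}

\begin{proof}
Let $R^{2s}=T/10$. By \eqref{eq.regular} we may assume $R\ge100r_*$. For $\lambda>1$ close to $1$, write
\[
\tilde f(y,t)=f(y_\lambda,t_\lambda),\qquad y_\lambda=x_*+\lambda(y-x_*),\qquad t_\lambda=\lambda^{2s}t-(\lambda-1)T/2 .
\]
If $(y,t)\in Q_R$ and $\tilde u(y,t)=0$, then \eqref{eq.conc} gives
\[
\lambda\Gamma(y)\ge(\lambda-1)(T-CR^2)+t_\lambda\ge\lambda t .
\]
So $\Omega\cap Q_R\subset\{\tilde u>0\}$. Let $f=\chi_Ru$ and $\xi=f-\tilde f$. In $\Omega\cap Q_R$ we have $\Lop\xi=\T_Ru-\lambda^{2s}\widetilde{\T_Ru}$. By Lemma \ref{lem.av}(b), Corollary \ref{cor.comp} applies with $a\asymp(\lambda-1)\uu_R$. Dividing by $\lambda-1$ and letting $\lambda\to1$,
\[
(T/2-2st)\,u_t\le(y-x_*)\cdot\nabla u+Cu\qquad\text{in }Q_{R/2}.
\]
Test this with $\chi_{2\rho}$ and with $(\chi_{R/8}-\chi_\rho)K(x-\cdot)$, and integrate by parts. This costs a factor $r_*/(T\rho)\asymp1/(|p|\rho)$. The remaining tail satisfies $|\partial_t\T_{R/8}u|\lesssim T^{-1}\T_\rho u$ by Lemma \ref{lem.av}. These are the required upper bounds. The lower bounds follow from $u_t\ge-Cu$ near the origin and $u_t\ge-C$ everywhere.
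\end{proof}

\section{Oscillation of the velocity}\label{sec.osc}

By \eqref{eq.tan} and \eqref{eq.regular}, $Q_\rho\cap\{\nu\cdot y>C\rho/\Lambda\}\subset\Omega$ for all $\rho\le r_*$. The first barrier in \eqref{eq.barriers} gives
\begin{equation}\label{eq.pos}
u\gtrsim\uu_\rho\qquad\text{in }Q_{\rho/2}\cap\{\nu\cdot y>\rho/8\},
\end{equation}
and also $\uu_{\rho/\Lambda}\gtrsim\Lambda^{-s}\uu_\rho$. We now fix $\Lambda$ so large that, after iteration,
\begin{equation}\label{eq.tails}
\uu_{\rho'}\lesssim(\rho'/\rho)^{3s/2}\uu_\rho\qquad\text{for }\rho\le\rho'\le r_* .
\end{equation}

\begin{lemma}\label{lem.osc}
For $\rho\le r_*/2$ we have $|\nabla w+pu|\lesssim|p|(\rho/r_*)^{1/2}u$ in $Q_\rho$.
\end{lemma}

\begin{proof}
Let $\bar u=\chi_{r_*}u$ and $z=\partial_j(\chi_{r_*}w)/(C|p|)$. By Lemma \ref{lem.slope} and \eqref{eq.regular}, we can choose $C$ so that $|z|\le u$ in $Q_{r_*/2}$. Moreover $|z|+\bar u\lesssim\uu_{r_*}$ in $\R^N\times I_{r_*}$, and $|\Lop z|+|\Lop\bar u|\lesssim r_*^{-2s}\uu_{r_*}$ in $\Omega\cap Q_{r_*}$.

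\step1{Small oscillation.} Let $m(\rho)$ and $M(\rho)$ be the infimum and supremum of $z/u$ in $\Omega\cap Q_\rho$, and let $\omega=M-m\le2$. Given a large integer $n$, one of the radii $\rho=2^{-2ni}r_*$, $1\le i\le n$, satisfies
\begin{equation}\label{eq.pigeon}
\omega(2^n\rho)-\omega(2^{-n}\rho)\le2/n .
\end{equation}
Put $\veps=1/n+2^{-ns/2}$, and let $\zeta$ be either $z-m(\rho)\bar u$ or $M(\rho)\bar u-z$. Then $\zeta\ge0$ in $Q_\rho$, and $-2u/n\le\zeta\le(\omega(\rho)+2/n)u$ in $Q_{2^n\rho}$. By \eqref{eq.tails}, in $\Omega\cap Q_\rho$,
\[
\av{\zeta_-}_\rho+\rho^{2s}|\Lop\zeta|\lesssim\veps\,\uu_\rho,\qquad\av{|\zeta|}_\rho\lesssim(\omega(\rho)+\veps)\,\uu_\rho .
\]
Suppose that $\omega(\rho)\ge C\veps$ with $C$ large. Let $\phi\ge0$ be a bump function of mass one in $B_{\rho/16}(\rho\nu/4)$. The two choices of $\zeta$ add up to $\omega(\rho)\bar u$. By \eqref{eq.pos}, one of them has $\int\zeta\phi\gtrsim\omega(\rho)\uu_\rho$ at time $0$. Testing its equation with $\phi$, we see that this persists for $t\in I_{c\rho}$, with $c>0$ small and independent of $n$. Hence $v=\zeta\mathbf 1_{B_{\rho/8}}\ge0$ satisfies $\rho^{2s}\Lop v\gtrsim\omega(\rho)\uu_\rho$ in $\Omega\cap Q_{c\rho}$. Lemma \ref{lem.comp} with $\xi=u$ gives $\zeta\gtrsim\omega(\rho)u$ in $Q_{c\rho/2}$. So $\omega(\rho)-\omega(c\rho/2)\gtrsim\omega(\rho)$, and \eqref{eq.pigeon} yields $\omega(\rho)\lesssim1/n$.

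In all cases $\omega(\rho)\lesssim\veps$. Thus, for every small $\eta>0$, there are a radius $\rho_1=c(\eta)r_*$ and a vector $b$ with $|\nabla w+bu|\le\eta|p|u$ in $Q_{\rho_1}$.

\step2{Flatness.} This inequality makes $w$ nonincreasing along $(e,b\cdot e-\eta|p|)$ for every unit vector $e$. So $\Gamma(y)\ge b\cdot y-\eta|p||y|$ near $0$, and \eqref{eq.tan} gives $|b-p|\le\eta|p|$. Hence $|\nabla w+pu|\le2\eta|p|u$ in $Q_{\rho_1}$.

Let $\rho\le\rho_1/4$ and $\ell=2\rho^{2s}/|p|$. Moving from the origin along $(-\nu,(1-2\eta)|p|)$, we find that $-\ell\nu$ is ice at time $\rho^{2s}$. At that time $w$ is nonincreasing along the unit vectors $e$ with $-\nu\cdot e\ge2\eta$. Together with \eqref{eq.tan}, this gives
\begin{equation}\label{eq.flat}
Q_\rho\cap\{\nu\cdot y>\sigma\rho\}\subset\Omega\cap Q_\rho\subset\{\nu\cdot y>-\sigma\rho\},\qquad\sigma=4\eta+\ell/\rho .
\end{equation}
By \eqref{eq.regular}, $\sigma$ is as small as we wish if $\eta$ and $\rho_1/r_*$ are small.

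\step3{Improvement of the exponent.} For $\zeta$ in the span of $z$ and $\bar u$, define
\[
\|\zeta\|_\rho=\uu_\rho^{-1}\Big(\sup_{I_\rho}\av{|\zeta|}_\rho+\rho^{2s}\sup_{\Omega\cap Q_\rho}|\Lop\zeta|\Big).
\]
By Corollary \ref{cor.comp}, $|\zeta|\lesssim\|\zeta\|_\rho\,u$ in $Q_{\rho/2}$. We claim that there is $\vartheta\in(0,1)$ with the following property. If \eqref{eq.flat} holds with $\sigma$ small enough, then
\[
\|\zeta-\beta\bar u\|_{\vartheta\rho}\le\vartheta^{1/2}\|\zeta\|_\rho\qquad\text{for some }\beta=O(\|\zeta\|_\rho).
\]
Rescale so that $\rho=\uu_\rho=\|\zeta\|_\rho=1$, and consider a sequence of configurations with $\sigma\to0$. Lemma \ref{lem.comp}, used in both directions, gives
\[
(\nu\cdot y-\sigma)_+^s\lesssim u\lesssim(\nu\cdot y+\sigma)_+^s,\qquad|\zeta|\lesssim u\qquad\text{in }Q_{1/2}.
\]
Cut off $\zeta$ and $u$ outside $B_{1/2}$. By these bounds and interior estimates, a subsequence converges uniformly in $Q_{1/4}$. The limits vanish for $\nu\cdot y\le0$, and solve the fractional heat equation with bounded right-hand side for $\nu\cdot y>0$. Fix $\gamma\in(1/2,s)$. By (A4), each limit is a multiple of $(\nu\cdot y)_+^s$ up to an error $O((|y|+|t|^{1/(2s)})^{s+\gamma})$. For $u$ the multiple is bounded below. If $\beta$ is the quotient of the two multiples, then
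\[
\av{|\zeta-\beta\bar u|}_\vartheta\lesssim\vartheta^{s+\gamma}+o(1)\ \text{ in }I_\vartheta,\qquad|\Lop(\zeta-\beta\bar u)|\lesssim1,\qquad\uu_\vartheta\gtrsim\vartheta^s .
\]
So $\|\zeta-\beta\bar u\|_\vartheta\lesssim\vartheta^\gamma+o(1)$, and the claim follows for $\vartheta$ small.

We iterate the claim, starting from $\|z\|_{\rho_1/4}\lesssim1$. This gives a vector $b$ with $|\nabla w+bu|\lesssim|p|(\rho/r_*)^{1/2}u$ in $Q_\rho$ for all $\rho\le r_*/2$. The argument at the beginning of Step 2 shows that $b=p$.
\end{proof}

In particular, a nonzero supergradient is the limit of $-\nabla w/u$ at the origin, so it is unique. Since the superdifferential is convex, it is a single point. A semiconcave function with this property at all points is $C^1$. Hence $\Gamma\in C^1$ and $p=\nabla\Gamma(0)$.

\section{Regularity along the free boundary}\label{sec.reg}

Lemma \ref{lem.osc} only covers times $|t|<\rho^{2s}$, while the front needs a time $|p|\rho$ to cross $B_\rho$. We bridge this gap by estimating the second derivatives of $w$ in directions tangent to the free boundary.

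\begin{lemma}\label{lem.hess}
Let $d\le cr_*$ with $c$ small, and let $Y_0=(d\nu',0)$ with $|\nu'|=1$ and $\nu'\cdot\nu\ge3/4$. For $Z=(e,p\cdot e)$ with $|e|=1$,
\[
\Big|\partial_Z\Big(\frac{\nabla w}u\Big)(Y_0)\Big|\lesssim\frac{|p|}{(d\,r_*)^{1/2}} .
\]
\end{lemma}

\begin{proof}
\step1{Interior bounds.} By \eqref{eq.pos} with $\rho=4d$, we have $Y_0+Q_{d/8}\subset\Omega$ and $u(Y_0)\asymp\uu_d$. Interior estimates give $|\nabla u(Y_0)|\lesssim u(Y_0)/d$. Apply (A1) and (A2) to the difference quotients of $\chi_du$ in time, using Lemma \ref{lem.acc}. We obtain $|u_t(Y_0)|\lesssim u(Y_0)/(|p|d)$. In particular, $|\partial_Zu(Y_0)|\lesssim u(Y_0)/d$.

\step2{Comparison of second differences.} Let $r=(dr_*)^{1/2}$. By Lemma \ref{lem.osc}, $|\partial_Zw|\le\omega u$ in $Q_{2r}$ with $\omega=C|p|(r/r_*)^{1/2}$. Let $\veps>0$ be small, and put $H=(0,\veps\omega)$. For $Y\in Q_r$,
\begin{equation}\label{eq.sand}
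w(Y-H)\le w(Y\pm\veps Z)\le w(Y+H).
\end{equation}
Consider $\xi=\delta^2_{\veps Z}(\chi_rw)-4\delta^2_{2H}(\chi_rw)$.

Suppose that $w(Y-H)=0$, and set $a=w(Y+H)-w(Y)$. Then $\delta^2_{\veps Z}w(Y)\le2a$. As $e^{Ct}u$ is nondecreasing in $t$, we have $w(Y)\le(1+o(1))a$ and $w(Y+2H)-w(Y+H)\ge(1-o(1))a$ when $\veps\to0$. So $\delta^2_{2H}w(Y)\ge a/2$, and $\xi(Y)\le0$.

Thus, where $\xi>0$ in $Q_r$, the points $Y$ and $Y\pm\veps Z$ lie in $\Omega$ by \eqref{eq.sand}. At such points
\[
\Lop\xi\le\delta^2_{\veps Z}F_r-4\delta^2_{2H}F_r .
\]

\step3{Estimate of the averages.} Lemma \ref{lem.slope} and \eqref{eq.wbounds} give $\sup_{B_\rho}w(\cdot,0)\lesssim|p|\rho\,\uu_\rho$ for $\rho\le r_*$. By \eqref{eq.split}, \eqref{eq.regular} and Lemma \ref{lem.av}(c), we get $m_r\lesssim|p|r\uu_r$. The time components of $Z$ and $H/\veps$ are $O(|p|)$. We bound the spatial second derivatives by \eqref{eq.wbounds}, the mixed ones by Lemma \ref{lem.av}(b), and those in time by Lemma \ref{lem.acc}. All three give the same size:
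\[
\av{|\xi|}_r+r^{2s}\big(|\delta^2_{\veps Z}F_r|+|\delta^2_{2H}F_r|\big)\lesssim\veps^2\,\frac{|p|}r\,\uu_r\qquad\text{in }Q_r.
\]
Corollary \ref{cor.comp} yields $\xi\lesssim\veps^2|p|u/r$ in $Q_{r/2}$. Letting $\veps\to0$ and using Step 1,
\[
\partial_Z^2w\le16\,\omega^2u_t+C\frac{|p|}ru\lesssim\Big(\frac{|p|\,r}{r_*d}+\frac{|p|}r\Big)u=\frac{2|p|}r\,u\qquad\text{at }Y_0 .
\]

\step4{Conclusion.} The matrix $D^2w+Cu\,\mathrm{Id}$ is nonnegative, and $|p|/r\gtrsim1$. So $|\partial_Z\partial_{Z'}w(Y_0)|\lesssim|p|u/r$ for any two directions $Z=(e,p\cdot e)$ and $Z'=(e',p\cdot e')$ as above. Since $\partial_{e'}w/u=\partial_{Z'}w/u-p\cdot e'$,
\[
\partial_Z\Big(\frac{\partial_{e'}w}u\Big)=\frac{\partial_Z\partial_{Z'}w}u-\frac{\partial_{Z'}w}u\,\frac{\partial_Zu}u .
\]
By Lemma \ref{lem.osc} and Step 1, the last term is $O(|p|(d/r_*)^{1/2}/d)$.
\end{proof}

\begin{proposition}\label{prop.holder}
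Let $0<\alpha\le1/2$. Assume that $r_*\gtrsim|p|^{1/\alpha}$ at all free boundary points near $(\bar x,\bar t)$ with $p\ne0$. Then $\Gamma\in C^{1,\alpha}$ near $\bar x$.
\end{proposition}

\begin{proof}
Let $p=\nabla\Gamma(x)$, $\nu=-p/|p|$ and $d=|x'-x|\le c|p|^{1/\alpha}$. Suppose for the moment that $|\nabla\Gamma-p|\le|p|/10$ on the segment $[x,x']$. For $y$ in this segment put $Y(y)=(y+d\nu,\Gamma(y))$. We apply Lemmas \ref{lem.osc} and \ref{lem.hess} with the origin at $(y,\Gamma(y))$. The velocity of the path $Y$ is a tangent direction at that point. Integrating along the path, and using Lemma \ref{lem.osc} at both ends, we obtain
\begin{equation}\label{eq.half}
|\nabla\Gamma(x')-p|\lesssim|p|\,\big(d/|p|^{1/\alpha}\big)^{1/2}.
\end{equation}
If $c$ is small, the right-hand side is below $|p|/20$. Since $\nabla\Gamma$ is continuous, a continuity argument along the segment removes the provisional assumption. As $\alpha\le1/2$, \eqref{eq.half} gives $|\nabla\Gamma(x')-\nabla\Gamma(x)|\lesssim d^\alpha$.

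The same holds with $x$ and $x'$ exchanged. In the remaining case both gradients are $O(d^\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}\textup{(b)} and \textup{(c)}]
Every exponent in \eqref{eq.alpha} is below $1/2$. Combine Propositions \ref{prop.rstar} and \ref{prop.holder}, with $\alpha=2s-1$ if $s<3/4$, and with any $\alpha<1/2$ if $s=3/4$.
\end{proof}

\section{The endpoint exponent}\label{sec.end}

In this section $s>3/4$ and $\alpha=2-2s<2s-1$. We define $r_*$ by Proposition \ref{prop.rstar} with the exponent $\alpha/2$. By Proposition \ref{prop.holder}, Theorem \ref{thm.main}(d) follows from the next result. The idea is that the ice is so thin at the intermediate scales that the errors of Lemma \ref{lem.thin} can be summed.

\begin{proposition}
If $r_0$ is small enough, then $S_{r_*}\le C(r_0)\,r_*^\alpha$.
\end{proposition}

\begin{proof}
Fix $\Lambda_1\ge\Lambda$ such that $S_{r_0}\le\Lambda_1r_0^\alpha$ for all positions of the origin. Let $R$ be the smallest $r_k\ge r_*$ with $S_{r_k}\le\Lambda_1r_k^\alpha$. It is enough to prove
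\begin{equation}\label{eq.goal}
S_{r_*}\lesssim(r_*/R)^\alpha S_R .
\end{equation}
We may assume that $R/r_*$ is larger than any given constant. The implicit constants below do not depend on $\Lambda_1$ or $r_0$.

\step1{Summable thinness.} The radii $r_k\in(r_*,R)$ have $S_{r_k}>\Lambda r_k^{2s-1}$. So they are $\delta$-thin, and \eqref{eq.decay} holds for them with the exponent $\alpha/2$. For $r_*\le r\le R$ we therefore have
\[
S_r\gtrsim r^\alpha,\qquad|p|\lesssim S_{r_*}\lesssim(r_*/r)^{\alpha/2}S_r .
\]
By Lemma \ref{lem.life}, if $r$ is $\delta'$-thick then $(\delta')^{N+4}\lesssim r^{4s-3}+(r_*/r)^{\alpha/2}$. Let
\[
\veps(r)=r^c+(r_*/r)^c,\qquad J=[Mr_*,R],
\]
with $c>0$ small. If $M$ is large and $r_0$ is small, the sum $E$ of $\veps(r)$ over the radii $2^{-j}R\in J$ is as small as we wish. Each $r\in J$ is $C\veps(r)$-thin, and Lemma \ref{lem.thin}(b) gives, at time $0$,
\begin{equation}\label{eq.hsmall}
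r^{2s}\uu_r+r^{2s}\Big(\fint_{B_r}|h|^q\Big)^{1/q}\lesssim\veps(r)\,\kappa\,r^2,\qquad\kappa:=\sup_{\rho\in J}\ww_\rho/\rho^2 .
\end{equation}

\step2{Quadratic expansion of $w$.} We use Lemma \ref{lem.thin}(c) with the radius $R$. Let $r\in J$ with $r\le R/4$. Split $B_R$ into a ball of radius between $2r$ and $4r$, and dyadic annuli of outer radii $\rho=2^{-j}R$. By \eqref{eq.hsmall}, the potential of the part of $h$ in the ball is $O(\veps(r)\kappa r^2)$ in $B_r$. The potential of the part in an annulus has second derivatives $O(\veps(\rho)\kappa)$ and third derivatives $O(\veps(\rho)\kappa/\rho)$ in $B_r$. Taylor expansion gives a quadratic polynomial $P_r$ with
\[
|w(\cdot,0)-P_r|\lesssim\Big(\veps(r)\kappa+\frac rR\,\frac{\ww_R}{R^2}\Big)r^2\ \text{ in }B_r,\qquad|D^2P_r|\lesssim\frac{\ww_R}{R^2}+E\kappa .
\]
As in Lemma \ref{lem.thin}(d), it follows that $\sup_{B_r}w(\cdot,0)\lesssim(\ww_R/R^2+E\kappa)r^2$. By \eqref{eq.split}, $\kappa\lesssim\ww_R/R^2+E\kappa$. Hence
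\begin{equation}\label{eq.kappa}
\kappa\asymp\ww_R/R^2 .
\end{equation}

Let $A$ be the matrix $D^2P_r$ at the radius where $\veps(r)$ is smallest. Summing the contributions of the annuli in between, we get $|D^2P_r-A|\lesssim\veps(r)\kappa$ for all $r$. Put $\veps_1(r)=(\veps(r)+r/R)^{1/2}$. Since $w\ge0$ and $w(0,0)=0$, the affine part of $P_r$ is $O(\veps_1\kappa r^2)$ in $B_r$. The variation of $w$ in time is controlled by \eqref{eq.hsmall}. Therefore
\begin{equation}\label{eq.quad}
w(y,t)=\tfrac12\,y\cdot Ay+O\big(\veps_1(r)\kappa r^2\big)\qquad\text{in }Q_r .
\end{equation}

\step3{The matrix $A$ is not small.} Suppose that $|A|\le\eta\kappa$. Let $r=\vartheta R$, where $\vartheta$ is a power of $\theta$. By \eqref{eq.split} and \eqref{eq.quad}, $\ww_r\lesssim(\eta+\vartheta^{1/2}+E^{1/2})\kappa r^2$. If $E\ll\vartheta$, Lemma \ref{lem.thin}(a) gives $\uu_r\gtrsim\vartheta^{2s-1}\uu_R$. We fix $\eta$ and $\vartheta$ small, and then $M$ and $r_0$ so that $E$ is small enough. Then $S_r\le\vartheta^\alpha S_R\le\Lambda_1r^\alpha$, which contradicts the choice of $R$. So $|A|>\eta\kappa$.

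Take $M'$ so large that $\veps_1\ll\eta$ on $[M'r_*,R/M']$. On this range, \eqref{eq.quad} and $w\ge0$ give $A\ge-C\veps_1\kappa\,\mathrm{Id}$. Let $e$ be a unit eigenvector for the largest eigenvalue of $A$. By \eqref{eq.quad}, the ice in $Q_r$ satisfies $|e\cdot y|\lesssim\veps_1(r)^{1/2}r$. The direction $e$ does not depend on $r$.

\step4{Sharp lower bound for the temperature.} Let $\rho_j=2^{-j-1}R/M'$, for $j\ge0$ and as long as $\rho_j\ge M'r_*$. By Step 3, the ice in $Q_{2\rho_j}$ lies in $\{|e\cdot y|\le\delta_j\rho_j\}$, where $\delta_j\le1/4$ and $\sum_j\delta_j^{2s-1}\lesssim1$. Put
\[
\Phi_j=\big(|e\cdot y|^{2s-1}-(\delta_j\rho_j)^{2s-1}\big)_+ .
\]
Corollary \ref{cor.comp} gives $u\ge b_0\Phi_0$ in $Q_{\rho_0}$, with $b_0\asymp R^{1-2s}\uu_R$. Assume that $u\ge b_i\Phi_i$ in $Q_{\rho_i}$ for all $i\le j$, with $b_i$ nonincreasing in $i$. Then $\uu_{\rho_j}\gtrsim b_j\rho_j^{2s-1}$.

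Let $\xi=b_j\Phi_{j+1}-u$. In $Q_{\rho_j}$, the set $\{\xi>0\}$ is contained in $\Omega$, and $\Lop\xi\le0$ on it. Moreover $\xi\le b_j(\delta_i\rho_i)^{2s-1}$ in $Q_{\rho_i}$ for $i\le j$, and $\xi\le b_j|y|^{2s-1}$ everywhere. Hence
\[
\av{\xi_+}_{\rho_j}\lesssim\sigma_j\,b_j\rho_j^{2s-1},\qquad\sigma_j:=2^{-j}+\sum_{i\le j}2^{i-j}\delta_i^{2s-1}.
\]
By Corollary \ref{cor.comp}, $\xi\lesssim\sigma_ju$ in $Q_{\rho_{j+1}}$. So we can take $b_{j+1}=b_j/(1+C\sigma_j)$. Since $\sum_j\sigma_j\lesssim1$, we have $b_j\gtrsim b_0$ for all $j$. At the last index this gives $\uu_{r_*}\gtrsim(r_*/R)^{2s-1}\uu_R$. By \eqref{eq.kappa}, $\ww_{r_*}\lesssim(r_*/R)^2\ww_R$. These two bounds give \eqref{eq.goal}.
\end{proof}

\section{The melting of a slab}\label{sec.slab}

\begin{proof}[Proof of Theorem \ref{thm.slab}]
By uniqueness, the solution is the constant extension of the one-dimensional solution. So we take $N=1$.

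\step1{The last point to melt.} The solution with datum $\veps$ for $x\le0$ and $-1$ for $x>0$ has the water region $\{x<\xi_0t^{1/(2s)}\}$, with $\xi_0>0$; see \cite[Theorem 3.1]{DEV}. Comparison with its translations and reflections gives $\Gamma(x)\le((1-|x|)_+/\xi_0)^{2s}$. The function $\Gamma$ is upper semicontinuous, so it has a maximum $t_0=\Gamma(x_0)$. We have $t_0>0$, since otherwise $h\ge0$ for all $t>0$, against the weak continuity at $t=0$. Hence $d:=1-|x_0|>0$. We move $x_0$ to the origin. At time $t_0$ we have $h=u$, and thus
\begin{equation}\label{eq.last}
\FL w(\cdot,t_0)=h_0-u(\cdot,t_0)\qquad\text{in }\R .
\end{equation}

\step2{Upper bound for the temperature.} The function $|x|^{2s-1}$ is $s$-harmonic for $x\neq0$, and $u(0,t)=0$ for $t\le t_0$. The maximum principle gives
\begin{equation}\label{eq.upper}
u(x,t)\le\veps\min\{|x|/d,1\}^{2s-1}\qquad\text{for }t\le t_0 .
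\end{equation}

\step3{Lower bound for $w$.} Let $\phi_r=r^{-1}\phi(\cdot/r)$ be a nonnegative bump function of mass one, supported in $(-r,r)$ with $r<d/2$. Put $\psi_r=(-\Delta)^{1-s}\phi_r$. Then $\phi_r''=-\FL\psi_r$, and \eqref{eq.last} gives
\[
\int w(\cdot,t_0)\,\phi_r''=-\int h_0\,\psi_r+\int u(\cdot,t_0)\,\psi_r .
\]
The function $\psi_r$ has integral zero and satisfies $|\psi_r|\lesssim|x|^{2s-3}$. For $|x|\ge d$ we have $-\psi_r\asymp|x|^{2s-3}$. Since $h_0+1$ equals $1+\veps$ outside the slab and vanishes inside, the first term on the right is at least $c\,d^{2s-2}$. By \eqref{eq.upper}, the second is bounded in absolute value by
\[
C\veps\int\min\{|x|/d,1\}^{2s-1}|x|^{2s-3}\dd x\le C\veps\,d^{2s-2}.
\]
The integral converges at the origin precisely because $s>3/4$. The constants $c$ and $C$ depend only on $s$. So for $\veps$ small we obtain $\sup_{B_r}w(\cdot,t_0)\gtrsim r^2$ for all $r<d/2$.

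\step4{Conclusion.} By \eqref{eq.upper}, $w(x,t_0)\lesssim r^{2s-1}(t_0-\Gamma(x))$ in $B_r$. Hence $t_0-\inf_{B_r}\Gamma\gtrsim r^{3-2s}$. The reverse inequality is Theorem \ref{thm.main}(d).
\end{proof}

\section{Comments and open problems}\label{sec.com}

$\bullet$ The optimal exponent $2-2s$ tends to $0$ as $s\to1^-$. This agrees with the corner of $\Gamma$ at a classical collision. Thus the long-range interaction rounds off the corner, by exactly $2-2s$ derivatives.

$\bullet$ For $s<3/4$, the exponent $2s-1$ is that of a backward selfsimilar singularity, with $\Gamma\approx t_0-c|x|^{2s}$. We have not decided for which $s$ such singularities exist. We expect them for $s$ slightly below $3/4$. For $s$ close to $1/2$ we expect instead that $\Gamma\in C^{1,1}$.

$\bullet$ At $s=3/4$ the integral in Section \ref{sec.slab} diverges logarithmically. This suggests a logarithmic correction to the rate $|x|^{3/2}$, which we have not proved.

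$\bullet$ It would be interesting to find the exact profile of $\Gamma$ at the singular points that attain the rate $|x|^{3-2s}$, and the structure of the set of these points.

\appendix

\section{A lower bound for the time derivative}

\begin{lemma}\label{lem.ut}
Let $h_0\in L^\infty(\R^N)$ and $\tau>0$. Then $u_t\ge-C$ in $\R^N\times(\tau,\infty)$, where $C$ depends only on $N$, $s$, $\tau$ and $\|h_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Let $\sigma>0$ and $v(\cdot,t)=(w(\cdot,t+\sigma)-w(\cdot,t))/\sigma$. Where $v_t<0$ we have $u(x,t)>0$, so $\Lop v_t=0$ there. By (A1), $(v_t)_-$ is a bounded subsolution in $\R^N\times(0,\infty)$. Let $\phi=(1+|\cdot-x|^2)^{-(N+2s)/2}$. By comparison with the fractional heat flow, it suffices to prove
\begin{equation}\label{eq.L2}
\int_{\tau/3}^{2\tau/3}\!\!\int v_t^2\,\phi\lesssim1,\qquad\text{uniformly in $x$ and $\sigma$.}
\end{equation}
By \eqref{eq.w}, $\Lop v=(h_-(\cdot,t+\sigma)-h_-(\cdot,t))/\sigma\le0$. This vanishes where $u(x,t)>0$, and $v_t\ge0$ elsewhere. Thus $v\Lop v\le0$ and $v_t\Lop v\le0$. Put
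\[
\mathcal E(f,g)(y)=\frac12\int\big(f(y)-f(z)\big)\big(g(y)-g(z)\big)K(y-z)\dd z,\qquad E(t)=\int\mathcal E(v,v)\,\phi .
\]
Integrating the two inequalities against $\phi$,
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int v^2\phi+E+\frac12\int v^2\FL\phi\le0,\qquad\int v_t^2\phi+\frac12E'+\int v_t\,\mathcal E(v,\phi)\le0 .
\]
For fixed $\sigma$, $v$ is Lipschitz and $\FL v$ is bounded, so both are justified by mollification in time. Since $|\FL\phi|\lesssim\phi$, the first gives $\int_0^\tau E\lesssim1$. Splitting the integral at $|y-z|=1$, we find $|\mathcal E(v,\phi)|\lesssim\phi\,(1+\mathcal E(v,v)^{1/2})$. So the second gives $\int v_t^2\phi+E'\lesssim1+E$. Multiplying by a cut-off in time and integrating, we get \eqref{eq.L2}.
\end{proof}

\section{Auxiliary results on the fractional heat equation}\label{app.lin}

Besides the maximum principle and the usual interior estimates, we have used the following facts.

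\smallskip
\noindent\textbf{(A1)} Let $\xi$ be continuous in an open set $W$, and $\Lop\xi\le a$ in $W\cap\{\xi>0\}$ for a constant $a\ge0$. Then $\Lop\xi_+\le a$ in $W$. This is the usual statement that the maximum of two subsolutions is a subsolution.

\smallskip
\noindent\textbf{(A2)} If $\xi\ge0$, $\Lop\xi\le a$ in $Q_1$ and $\av\xi_1\le a$ in $I_1$, then $\xi\lesssim a$ in $Q_{7/8}$. To see it, let $P$ be the backward heat kernel with pole in $Q_{7/8}$. Test with $P\psi$, where $\psi\in C_c^\infty(Q_1)$ equals $1$ near $\overline{Q_{7/8}}$. The error term is the adjoint of $\Lop$ applied to $P(1-\psi)$, which is $O((1+|y|)^{-N-2s})$.

\smallskip
\noindent\textbf{(A3)} If $\FL g\le f$ in $B_8$ with $f\ge0$, then $\int_{B_4}|\nabla g|\lesssim\av{|g|}_1+\int_{B_8}f$. Indeed, testing with a cut-off shows that $\FL g$ is a measure whose mass in $B_6$ obeys this bound. In $B_6$, $g$ is the potential of that measure plus an $s$-harmonic function. Finally, $\nabla G\in L^1_{\rm loc}$ because $2s>1$.

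\smallskip
\noindent\textbf{(A4)} (Fern\'andez-Real and Ros-Oton \cite[Theorem 1.5]{FR}, for a half-space.) Let $v$ be bounded, with $\Lop v=f$ in $Q_1\cap\{\nu\cdot y>0\}$ and $v=0$ in $Q_1\cap\{\nu\cdot y\le0\}$. For every $\gamma<s$, the quotient $v/(\nu\cdot y)^s$ is $C^\gamma$ in space and $C^{\gamma/(2s)}$ in time in $Q_{1/2}\cap\{\nu\cdot y\ge0\}$. Its norm is at most $C(\|v\|_{L^\infty}+\|f\|_{L^\infty})$.

\end{document}
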